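\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\h}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\BB}{\mathsf{B}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\qq}{\mathbf{q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
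\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator*{\wlim}{w-lim}

\begin{document}
\title[Mass-critical NLS in $\h^d$ without symmetry]{Global well-posedness and scattering for the mass-critical Schr\"odinger equation in hyperbolic spaces without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35P25, 35R01}
\keywords{Nonlinear Schr\"odinger equations, Scattering, Hyperbolic spaces, Inverse Strichartz inequalities}

\begin{abstract}
We show that the defocusing mass-critical nonlinear Schr\"odinger equation on $\h^d$ is globally well-posed and scatters for all data in $L^2(\h^d)$, in every dimension $d\ge2$. This was previously known for radial data in dimension three. The same conclusion holds for all mass-subcritical powers. For the focusing mass-critical equation we prove global well-posedness below the mass of the Euclidean ground state, with a spacetime bound that fails at that mass.
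\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the nonlinear Schr\"odinger equation (NLS) on the real hyperbolic space $\h^d$, $d\ge2$, with data of finite mass:
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\Delta_{\h^d}u=\mu|u|^{p-2}u,\\
u(0)=\phi\in L^2(\h^d).
\end{cases}
\end{equation}
The equation is defocusing if $\mu=1$ and focusing if $\mu=-1$. Our aim is a large data theory in $L^2$ that requires no symmetry of $\phi$ and no restriction on $d$.

\subsection{Setup}
A \emph{solution} on an interval $I$ is a function $u\in C(I;L^2)$ that lies in $L^p(J\times\h^d)$ for each compact $J\subset I$ and satisfies Duhamel's formula. Its mass $M(u)=\|u(t)\|_{L^2}^2$ is conserved. On $\R^d$, the scaling symmetry of the equation preserves the mass exactly when $p$ equals
\[
p_*=2+\frac4d .
\]
Also on $\h^d$, we call $p=p_*$ \emph{mass-critical} and $2<p<p_*$ \emph{mass-subcritical}. Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^{1+4/d}=0$ on $\R^d$. We put $M_*=\infty$ if $\mu=1$ and $M_*=M(Q)$ if $\mu=-1$.

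\subsection{History}
On $\R^d$, the mass-critical problem was solved for radial data in \cite{TVZ07,KTV} and for general data by Dodson \cite{D3,D2,Df}: every solution of mass less than $M_*$ scatters. These proofs use the concentration compactness method of Kenig and Merle \cite{KM}. They rest on inverse Strichartz theorems \cite{Bo,MV,BV}, which for $d\ge3$ are derived from Tao's bilinear restriction estimate \cite{Tao03}.

On $\h^d$, global Strichartz estimates are due to Anker and Pierfelice \cite{AP} and to Ionescu and Staffilani \cite{IS}, following \cite{Ba,BCS}. They give scattering for small data in $L^2$ when $2<p\le p_*$ \cite{AP}. Together with a Morawetz inequality, they give scattering for large data in $H^1$ in the defocusing energy-subcritical case \cite{IS}. The defocusing energy-critical problem was solved by Ionescu, Pausader and Staffilani \cite{IPS} on $\h^3$, and in \cite{ZZZ} in higher dimensions. For the focusing equation in $H^1$, see \cite{Ba,BD}.

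Less is known for large data below $H^1$. For the defocusing cubic equation on $\h^2$, which is mass-critical, Staffilani and Yu \cite{SY} proved scattering for radial data in $H^s$, $s>3/4$. Recently Gavrus \cite{Ga} proved global well-posedness for general data in $H^s$, $s>4/7$. The work closest to ours is that of Wilson and Yu \cite{WY}, who proved global well-posedness and scattering for the defocusing mass-critical equation with radial data in $L^2(\h^3)$. To our knowledge this is the only earlier large data scattering theorem in $L^2(\h^d)$.

\subsection{Motivation}
Both hypotheses of \cite{WY} enter through a change of variables that turns radial linear waves on $\h^3$ into radial linear waves on $\R^3$. Removing the radial hypothesis is not only a matter of replacing this device, because a new kind of concentration appears.

A wave packet of width $\lambda\ll1$ and frequency $\xi$ would stay coherent in flat space for a time $\lambda^2$, and travel a distance comparable to $|\xi|\lambda^2$. If this distance is small, the packet sees a Euclidean geometry. If it is large, the divergence of geodesics disperses the packet early. If it is comparable to one, the packet is a Gaussian beam which feels the curvature and the nonlinearity at the same order. Its envelope is then governed by the \emph{beam equation}
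\begin{equation}\label{beam}
i\partial_tu+\Delta u+|y|^2u=\mu|u|^{4/d}u,\qquad x=(s,y)\in\R\times\R^{d-1}.
\end{equation}
Radial data cannot produce such packets. For general data we need an inverse Strichartz inequality on $\h^d$ that detects them. We also need a large data theory for \eqref{beam}, whose potential is anisotropic and is not removed by the lens transform.

\subsection{Main results and discussion}

\begin{theorem}\label{thm main}
Let $d\ge2$, $\mu=1$, $2<p\le p_*$ and $\phi\in L^2(\h^d)$.
\begin{enumerate}
\item Problem \eqref{NLS} has a unique global solution $u$. Its mass is conserved, and the map $\phi\mapsto u$ is continuous from $L^2(\h^d)$ to $L^\infty(\R;L^2(\h^d))$.
\item We have $\|u\|_{L^p(\R\times\h^d)}\le C(d,p,\|\phi\|_{L^2})$, and there are $u_\pm\in L^2(\h^d)$ with
\[
\lim_{t\to\pm\infty}\|u(t)-e^{it\Delta_{\h^d}}u_\pm\|_{L^2(\h^d)}=0 .
\]
\end{enumerate}
\end{theorem}

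This covers all dimensions, all data, and all powers for which $L^2$ is not supercritical. The theorem of \cite{WY} is the case $d=3$, $p=p_*$, $\phi$ radial.

\begin{theorem}\label{thm foc}
Let $d\ge2$, $\mu=-1$, $p=p_*$ and $M<M(Q)$.
\begin{enumerate}
\item If $M(\phi)\le M$, the solution of \eqref{NLS} is global, and
$\|u\|_{L^p(I\times\h^d)}^p\le C(d,M)(1+|I|)$ for every interval $I$. No such bound holds for $M=M(Q)$.
\item Suppose that every solution with data in $H^1(\h^d)$ and mass at most $M$ lies in $L^p(\R\times\h^d)$. Then the conclusions of Theorem \ref{thm main} hold for all $\phi\in L^2(\h^d)$ with $M(\phi)\le M$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove that focusing solutions on $\h^d$ scatter for every mass below $M(Q)$. Part (2) only reduces that question to data in $H^1$.
\end{remark}

Both theorems depend on the following one.

\begin{theorem}\label{thm beam}
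Let $d\ge2$, $\mu=\pm1$ and $M<M_*$. Every solution of \eqref{beam} with $L^2$ data of mass at most $M$ is global, satisfies $\|u\|_{L^{p_*}(\R\times\R^d)}\le C(d,M)$, and scatters.
\end{theorem}

We follow the scheme of \cite{KM}, and we use the Euclidean theorem as a black box in the manner of \cite{IPS,WY}. No result of \cite{WY} is used. There are three further ingredients.

The first is an inverse Strichartz inequality proved without restriction theory. We begin by localizing to one time scale, a strategy taken from Jao, Killip and Visan \cite{JKV}. We then write a concentrating wave as a superposition of point sources. If the sources are placed at suitably nested times, the interaction of four of them is an oscillatory integral whose phase is concave in time. It is small unless the sources lie near one ray. For \eqref{beam} on bounded time intervals, an inverse theorem also follows from the work of Jao \cite{Jao}, which uses bilinear restriction estimates.

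The second is a two-parameter family of equations on $\R^d$. It contains the Euclidean equation and exact copies of \eqref{NLS} and \eqref{beam}, so all three kinds of concentration are handled by one continuity lemma.

The third replaces the long-time Strichartz estimates of \cite{D3,WY}. We compare a minimal counterexample with its image under a small symmetry, and deduce that it has finite energy. Here we use the reduced Duhamel formula of \cite{TVZ08} and the double Duhamel argument of \cite{CKSTT}. That compactness forces regularity in this way goes back at least to Tao \cite{Tao07}.

Sections \ref{sec prelim} and \ref{sec local} collect the linear and local theory. Section \ref{sec main} reduces the theorems to Propositions \ref{prop key} and \ref{prop rigid}. Section \ref{sec four} contains the four-wave estimate and an improved Strichartz inequality. Section \ref{sec frames} introduces frames and the limiting equations. The two propositions are proved in Sections \ref{sec key} and \ref{sec rigid}.

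\section{Preliminaries}\label{sec prelim}

\subsection{Notations}
We write $\rho=(d-1)/2$, $F(u)=|u|^{p-2}u$, $\sgn z=z/|z|$ (with $\sgn0=0$) and $\langle j\rangle=1+|j|$. The conjugate exponent of $q$ is $q'$, the $L^2$ pairing is $\langle\cdot,\cdot\rangle$, and $\avg_I=|I|^{-1}\int_I$. Implicit constants may depend on $d$, on $p$, and on the bounds assumed in the statement being proved. Subsequences are not relabeled.

\subsection{Hyperbolic geometry and the beam model}
We treat \eqref{NLS} and \eqref{beam} together, as
\begin{equation}\label{eq}
i\partial_tu+Lu=\mu F(u)\quad\text{on }\R\times X .
\end{equation}
We put $U(t)=e^{itL}$ and $Z(I)=L^p(I\times X)$.

\emph{Model $\HH$.} Here $X=\h^d$, $L=\Delta_{\h^d}+\rho^2$ and $2<p\le p_*$. The shift by $\rho^2$ only multiplies solutions by $e^{i\rho^2t}$. In horospherical coordinates $(s,y)\in\R\times\R^{d-1}$, the metric is $ds^2+e^{-2s}dy^2$, the volume is $e^{-2\rho s}ds\,dy$, and
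\begin{equation}\label{horo}
e^{-\rho s}Le^{\rho s}=\partial_s^2+e^{2s}\Delta_y,\qquad
\cosh\dist\big((s,y),(s',y')\big)=\cosh(s-s')+\tfrac12e^{-s-s'}|y-y'|^2 .
\end{equation}
Let $\G$ be the group of isometries, acting on functions by composition.

\emph{Model $\BB$.} Here $X=\R^d$, $L=\Delta+|y|^2$ and $p=p_*$. Let $\G$ consist of the unimodular multiples of the operators
\[
W(z)f(x)=e^{i\xi\cdot(x-x_0/2)}f(x-x_0),\qquad z=(x_0,\xi)\in\R^{2d}.
\]
Let $\Gamma_t$ be the linear flow of $\dot x=2\xi$, $\dot\xi=2(0,y)$. It preserves the symplectic form $[(x,\xi),(x',\xi')]=\xi\cdot x'-x\cdot\xi'$, and
\begin{equation}\label{weyl}
U(t)W(z)=W(\Gamma_tz)U(t),\qquad W(z)^{-1}W(\zeta)W(z)=e^{i[\zeta,z]}W(\zeta).
\end{equation}

In both models, each $\pi\in\G$ preserves all Lebesgue norms and commutes with $F$, and $\pi[t]:=U(t)\pi U(-t)$ belongs to $\G$. Hence $u(t)\mapsto\pi[t]u(t)$ maps solutions to solutions. Every sequence in $\G$ has a subsequence that converges strongly, or converges weakly to zero, on $L^2$.

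\subsection{The Schr\"odinger kernels}
Let $K_t(x,a)$ be the kernel of $U(t)$. It is symmetric, and $K_{-t}=\overline{K_t}$. For $t>0$ we write $K_t=t^{-d/2}Ae^{i\varphi_t}$. In $\BB$, with $a=(s',y')$, Mehler's formula gives
\[
A=c\Big(\frac{t}{\sinh2t}\Big)^\rho,\qquad
\varphi_t(x,a)=\frac{(s-s')^2}{4t}+\frac{(|y|^2+|y'|^2)\cosh2t-2y\cdot y'}{2\sinh2t}.
\]
In $\HH$, with $r=\dist(x,a)$, we set $\varphi_t=r^2/4t$. This defines $A=A(t,r^2)$.

\begin{lemma}\label{lem amp}
In $\HH$, each function $(t\partial_t)^j\partial_\varrho^kA(t,\varrho)$ is bounded on bounded subsets of $(0,\infty)\times[0,\infty)$.
\end{lemma}

\begin{proof}
Let $\mathsf D=-(\sinh r)^{-1}\partial_r$. By \cite[Section 3]{AP}, $t^{1/2}K_t$ is a constant multiple of
\[
\mathsf D^{\rho}e^{ir^2/4t}\quad(d\text{ odd}),\qquad
\int_r^\infty\big(\mathsf D^{d/2}e^{i\tilde r^2/4t}\big)\frac{\sinh\tilde r\,d\tilde r}{\sqrt{\cosh\tilde r-\cosh r}}\quad(d\text{ even}).
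\]
In the variable $\varrho=r^2$ we have $\mathsf D=-2\sqrt\varrho\,(\sinh\sqrt\varrho)^{-1}\partial_\varrho$. Therefore
$\mathsf D^me^{i\varrho/4t}=t^{-m}e^{i\varrho/4t}\sum_{0\le l<m}t^lb_l(\varrho)$,
where $b_l$ is smooth on $[0,\infty)$ and each of its derivatives is bounded by a polynomial times $e^{-m\sqrt\varrho}$. This settles odd $d$.

For even $d$, substitute $\tilde r^2=\varrho+\varsigma$. The quotient $(\cosh\sqrt{\varrho+\varsigma}-\cosh\sqrt\varrho)/\varsigma$ is smooth and positive, so
\[
A(t,\varrho)=\sum_lt^{l}\cdot t^{-1/2}\int_0^\infty e^{i\varsigma/4t}\varsigma^{-1/2}\,\tilde b_l(\varrho,\varsigma)\,d\varsigma .
\]
Here $\tilde b_l$ is smooth, and all its derivatives decrease rapidly in $\varsigma$, locally uniformly in $\varrho$. Splitting at $\varsigma=t$ and integrating by parts shows that such an integral is $O(t^{1/2})$. Finally, $t\partial_t$ acts on $t^{-1/2}\int$ by replacing $\tilde b_l$ with $\varsigma\partial_\varsigma\tilde b_l$.
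\end{proof}

\subsection{Strichartz estimates}
Define $\T f(t)=U(t)f$ and $\D G(t)=\int_{-\infty}^tU(t-t')G(t')\,dt'$. In both models,
\begin{equation}\label{ker}
|K_t(x,a)|\lesssim|t|^{-d/2}+|t|^{-1},
\end{equation}
and in $\HH$ the right side may be multiplied by $e^{-\rho r/2}$. For $2<q\le p_*$,
\begin{equation}\label{disp}
\|U(t)\|_{L^{q'}\to L^q}\lesssim
\begin{cases}
|t|^{-d(1/2-1/q)},&|t|\le1,\\
|t|^{-3/2}\ \text{in }\HH,\quad e^{-c|t|}\ \text{in }\BB,&|t|\ge1,
\end{cases}
\end{equation}
\begin{equation}\label{str}
\|\T f\|_{L^q_{t,x}}\lesssim\|f\|_{L^2},\qquad
\|\D G\|_{L^\infty_tL^2_x\cap L^q_{t,x}}\lesssim\|G\|_{L^{q'}_{t,x}} .
\end{equation}
For $\HH$ these are proved in \cite[Section 3]{AP}. For $\BB$ they follow from Mehler's formula, interpolation and the $TT^*$ argument.

\subsection{Two further tools on $\h^d$}
The local smoothing estimate \cite[Theorem 1.2]{Kai} gives, for every ball $B$ of radius $R$,
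\begin{equation}\label{smooth}
\|\T f\|_{L^2(\R\times B)}\lesssim_R\|(-L)^{-1/4}f\|_{L^2}.
\end{equation}
Next, fix $\Pi=m(\sqrt{-L})$, where $m$ is real and smooth, $m=0$ on $[0,1]$, and $m=1$ on $[2,\infty)$.

\begin{lemma}\label{lem high}
In $\HH$, $\|\Pi^2U(t)\|_{L^{p'}\to L^p}\lesssim|t|^{-3}$ for $|t|\ge1$.
\end{lemma}

\begin{proof}
We use the facts on the spherical transform collected in \cite[Section 2]{IS}. The kernel is
\[
k_t(r)=c\int_1^\infty m(\nu)^2e^{-it\nu^2}\Phi_\nu(r)\,|\mathbf c(\nu)|^{-2}\,d\nu ,
\]
where $|\mathbf c(\nu)|^{-2}$ is a symbol of order $d-1$. The integral formula for the spherical function $\Phi_\nu$ gives $|\partial_\nu^k\Phi_\nu(r)|\le r^k\Phi_0(r)\lesssim\langle r\rangle^{k+1}e^{-\rho r}$. After $d+1$ integrations by parts we obtain $|k_t(r)|\lesssim|t|^{-3}\langle r\rangle^{d+2}e^{-\rho r}$.

Consider the part of $k_t$ in $j\le r<j+1$. Its $L^1\to L^\infty$ norm is $O(|t|^{-3}\langle j\rangle^{d+2}e^{-\rho j})$. Its $L^2\to L^2$ norm is at most the integral of $|k_t|\Phi_0$ over that shell, which is $O(|t|^{-3}\langle j\rangle^{d+3})$. Interpolate and sum over $j$.
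\end{proof}

\section{Local Theory, Stability and Known Large Data Results}\label{sec local}

If $u$ solves \eqref{eq} on $I=(t_1,t_2)$ with $u(t_1)=U(t_1)f$, then its extension by zero solves
\begin{equation}\label{volt}
w=\one_I\big(\zeta-i\mu\D F(w)\big)
\end{equation}
with $\zeta=\T f$. The next lemma applies to any bounded operator $\D:L^{p'}_{t,x}\to L^p_{t,x}$ that is causal, meaning that $\D G$ vanishes before any time before which $G$ vanishes. Its constants depend on $\D$ only through the norm.

\begin{lemma}[Stability]\label{lem stab}
For $\zeta\in L^p_{t,x}$, equation \eqref{volt} has at most one solution in $L^p_{t,x}$. Suppose that $\tilde w$ is supported in $I$, that $\|\tilde w\|_{L^p}\le A$, and that
\[
\big\|\tilde w-\one_I\big(\zeta-i\mu\D F(\tilde w)\big)\big\|_{L^p}\le\eps\le\eps_0(A).
\]
Then \eqref{volt} has a solution $w$, and $\|w-\tilde w\|_{L^p}\le C(A)\eps$.
\end{lemma}

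\begin{proof}
We have $\|F(a)-F(b)\|_{L^{p'}}\lesssim(\|a\|_{L^p}+\|b\|_{L^p})^{p-2}\|a-b\|_{L^p}$. Divide $I$ into $O_A(1)$ intervals on which $\tilde w$ has small norm, and solve for $w-\tilde w$ on them in turn by contraction. For uniqueness, use intervals on which two given solutions are both small.
\end{proof}

Together with \eqref{str}, this gives the usual local theory (compare \cite[Chapter 4]{Caz}).

\begin{proposition}[Local well-posedness]\label{prop LWP}
Each $\phi\in L^2(X)$ generates a unique maximal solution $u$ of \eqref{eq}, and its mass is constant.
\begin{enumerate}
\item For $\phi$ in a compact set, $u$ exists with $Z$ norm at most $1$ on a fixed neighborhood of $0$. If the $Z$ norm on the forward lifespan is finite, then $u$ is global and scatters forward in time.
\item If $0\in\bar I$ and $\|\T\phi\|_{Z(I)}$ is small, then $u$ exists on $I$ and $\|u\|_{Z(I)}\lesssim\|\T\phi\|_{Z(I)}$.
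\item If $0\in\bar I$, $\|u\|_{Z(I)}\le A$ and $\|\tilde\phi-\phi\|_{L^2}\le\eps_0(A)$, then the solution $\tilde u$ with data $\tilde\phi$ exists on $I$, and $\|\tilde u-u\|_{L^\infty(I;L^2)\cap Z(I)}\le C(A)\|\tilde\phi-\phi\|_{L^2}$.
\end{enumerate}
\end{proposition}

We use two large data theorems.

\begin{theorem}[Dodson \cite{D3,D2,Df}]\label{thm D}
Let $d\ge2$. Every solution of $i\partial_tv+\Delta v=\mu|v|^{4/d}v$ on $\R^d$ with $L^2$ data of mass less than $M_*$ is global and lies in $L^{p_*}(\R\times\R^d)$.
\end{theorem}

\begin{theorem}[Ionescu--Staffilani \cite{IS}]\label{thm IS}
Let $d\ge2$, $\mu=1$, $2<p\le p_*$ and $\phi\in H^1(\h^d)$. Then the solution of \eqref{NLS} is global and lies in $L^p(\R\times\h^d)$.
\end{theorem}

\section{The Proof of the Main Theorems}\label{sec main}

Fix a model $X$ and $\ell\in\{1,\infty\}$. Let $S_\ell(M)$ be the supremum of $\|u\|_{Z(I)}$ over all solutions of mass at most $M$ on compact intervals $I$ with $|I|\le\ell$. Put
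\[
M_c=M_c(X,\ell)=\sup\{M:S_\ell(M)<\infty\}.
\]
By Proposition \ref{prop LWP}, $M_c>0$, and solutions of mass less than $M_c$ are global. If $M_c<\infty$, then after a time translation there are solutions $u_n$ on compact intervals $I_n\ni0$ with
\begin{equation}\label{bad}
|I_n|\le\ell,\qquad\limsup_nM(u_n)\le M_c,\qquad\|u_n\|_{Z(I_n\cap\{\pm t>0\})}\to\infty\quad\text{for both signs.}
\end{equation}

\begin{proposition}[Key proposition]\label{prop key}
Assume $M_c<M_*$. If $X=\HH$ and $p=p_*$, assume also Theorem \ref{thm beam}. Then for every sequence satisfying \eqref{bad}, there are $\pi_n\in\G$ such that a subsequence of $\pi_n^{-1}u_n(0)$ converges in $L^2$.
\end{proposition}

The proof is in Section \ref{sec key}.

\begin{definition}
A nonzero global solution $u$ is \emph{almost periodic} if $u(t)=\pi_t\psi_t$, where $\pi_t\in\G$ and $\{\psi_t:t\in\R\}$ is precompact in $L^2$.
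\end{definition}

\begin{corollary}\label{cor ap}
Under the hypotheses of Proposition \ref{prop key} with $\ell=\infty$, there is an almost periodic solution with $M(u)\le M_c$ and $\|u\|_{Z(\R)}=\infty$.
\end{corollary}

\begin{proof}
Let $u$ be the maximal solution whose data is the limit given by Proposition \ref{prop key}. By Proposition \ref{prop LWP}, its $Z$ norm is infinite in both time directions. So Proposition \ref{prop key} applies to $u(t_n+\cdot)$ for any times $t_n$ in the lifespan. It gives $\tilde\pi_n\in\G$ with $\tilde\pi_n^{-1}u(t_n)\to\psi\ne0$ along a subsequence.

Fix an injective compact operator $\mathcal C$ on $L^2$, and choose $\pi_t$ so that $\|\mathcal C\pi_t^{-1}u(t)\|\ge\frac12\sup_{\pi\in\G}\|\mathcal C\pi^{-1}u(t)\|$. Then $\pi_{t_n}^{-1}\tilde\pi_n$ has no weakly null subsequence, so it has a strongly convergent one. Hence $\{\pi_t^{-1}u(t)\}$ is precompact. By Proposition \ref{prop LWP}(1), $u$ is global.
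\end{proof}

\begin{proposition}[Rigidity]\label{prop rigid}
\begin{enumerate}
\item In $\HH$, every almost periodic solution belongs to $H^1(\h^d)$ at some time.
\item In $\BB$, there is no almost periodic solution of mass less than $M_*$.
\end{enumerate}
\end{proposition}

The proof is in Section \ref{sec rigid}.

\begin{proof}[Proof of Theorem \ref{thm beam}]
If $M_c(\BB,\infty)<M_*$, then Corollary \ref{cor ap} contradicts Proposition \ref{prop rigid}(2). So $M_c(\BB,\infty)\ge M_*$, and Proposition \ref{prop LWP} gives the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
If $M_c(\HH,\infty)<\infty$, then Corollary \ref{cor ap} and Proposition \ref{prop rigid}(1) give a solution with $H^1$ data and infinite $Z(\R)$ norm. This contradicts Theorem \ref{thm IS}. So $S_\infty(M)<\infty$ for all $M$, and Proposition \ref{prop LWP} gives the remaining assertions.
\end{proof}

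\begin{proof}[Proof of Theorem \ref{thm foc}]
The previous argument shows that $M_c(\HH,\infty)>M$ under the hypothesis of (2), which proves (2). For (1), suppose $M_c(\HH,1)<M(Q)$. By subdividing the intervals we may arrange \eqref{bad} with $|I_n|\to0$. Then Proposition \ref{prop key} and Proposition \ref{prop LWP}(1) bound $\|u_n\|_{Z(I_n)}$ along a subsequence, a contradiction. The failure of the bound at $M(Q)$ is shown in Remark \ref{rem sharp}.
\end{proof}

\section{A Four-Wave Estimate and an Improved Strichartz Inequality}\label{sec four}

In this section $p=p_*$, and $X$ is either model.

\subsection{The four-wave estimate}
Fix positive constants $\tau_0,\eta,R,V$, and let $0<\tau\le\tau_0$. Let $I$ be a compact interval and $\sigma_1,\dots,\sigma_4\in\R$. Write $l_i=\sigma-\sigma_i$, and assume that for all $\sigma\in I$,
\begin{equation}\label{nest}
0<\delta\le l_1\le l_2/N,\qquad l_2\le1/N,\qquad\eta\le l_4\le l_3-\eta,\qquad l_3\le1 .
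\end{equation}
Let $a_1,\dots,a_4\in X$. In $\HH$ we assume that $a_i\in B(x_0,R)$, that $\dist(a_1,a_2)\le Vl_2$ on $I$, and that $\chi\in C_c^\infty(B(x_0,R))$. In $\BB$ we take $\chi=1$, and we understand the $x$ integral below as a limit with the factor $e^{-\eps|x|^2}$.

\begin{lemma}\label{lem four}
If $N$ is large in terms of $\tau_0,\eta,R,V$, there is a point $a_*$, independent of $a_4$, such that
\[
\Big|\int_I\int_X\chi\,K_{\tau l_1}(x,a_1)\overline{K_{\tau l_2}(x,a_2)}K_{\tau l_3}(x,a_3)\overline{K_{\tau l_4}(x,a_4)}\,dx\,d\sigma\Big|
\le\frac{C'\tau^{-3d/2}}{1+\tau^{-1/2}\dist(a_4,a_*)} .
\]
The constant $C'$ depends only on $d,\tau_0,\eta,R,V,\delta$ and on bounds for the derivatives of $\chi$.
\end{lemma}

\begin{proof}
In Steps 1 and 2 the constants $c,C$ are independent of $N$ and $\delta$. Put
\[
\varphi_i(\sigma,x)=\tau\varphi_{\tau l_i}(x,a_i),\qquad\xi_i=\nabla\varphi_i,\qquad\W_i=\nabla^2\varphi_i,\qquad\Phi=\varphi_1-\varphi_2+\varphi_3-\varphi_4 .
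\]
The phase of the integrand is $\Phi/\tau$. We write $\W_i[v]=\W_i(v,v)$.

\emph{Step 1: The critical point.} The Hessian $\W_i$ has the eigenvalue $1/(2l_i)$ in one direction, and the eigenvalue $\nu_i\coth(2\nu_il_i)$ on its orthogonal complement. In $\HH$ the direction is $\xi_i$, and $\nu_i=|\xi_i|=\dist(x,a_i)/(2l_i)$. In $\BB$ the direction is the $s$ axis, and $\nu_i=\tau$. Thus $1/(2l_i)\le\W_i\le C/l_i$ on $\Omega$, where $\Omega=\overline{B(x_0,R+1)}$ in $\HH$ and $\Omega=\R^d$ in $\BB$. By \eqref{nest}, $\nabla^2\Phi\ge1$ on $\Omega$ for large $N$. In $\HH$ we also have
\[
\Phi\ge\frac1{4l_1}-\frac C{l_2}-C>\Phi(\sigma,a_1)\quad\text{on }\partial\Omega .
\]
So $\Phi(\sigma,\cdot)$ has exactly one critical point $x(\sigma)$ in $\Omega$. It is an interior minimum and depends smoothly on $\sigma$. Put $\Psi(\sigma)=\Phi(\sigma,x(\sigma))$. At this point define
\[
\pp=\xi_1-\xi_2=\xi_4-\xi_3,\qquad\qq=\xi_1-\xi_4 .
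\]
In $\HH$, $|\xi_3|,|\xi_4|\le C$, so $|\pp|\le C$. Moreover,
$2l_2|\xi_2|\le\dist(a_1,a_2)+2l_1|\xi_1|\le Vl_2+2l_1(|\xi_2|+|\pp|)$.
Hence in $\HH$ all four vectors $\xi_i$ are bounded by $C$ at $x(\sigma)$.

\emph{Step 2: Concavity.} Let $\mathcal V=0$ in $\HH$ and $\mathcal V=\tau^2|y|^2$ in $\BB$. A \emph{ray} is a curve $\gamma(\sigma)$ with $\dot\gamma=2v$ and $\nabla_\sigma v=\nabla\mathcal V$. The ray through $(\sigma,x)$ with $v=\xi_i$ passes through $a_i$ at time $\sigma_i$. Since $\partial_\sigma\varphi_i+|\xi_i|^2=\mathcal V$, along any ray we have
\[
\frac d{d\sigma}\varphi_i=|v|^2+\mathcal V-|v-\xi_i|^2,\qquad\nabla_\sigma(v-\xi_i)=-2\W_i(v-\xi_i).
\]
The terms $|v|^2+\mathcal V$ cancel in the alternating sum. Therefore
$\frac{d^2}{d\sigma^2}\Phi=4\sum_i(-1)^{i-1}\W_i[v-\xi_i]$ along the ray.

Fix $\sigma$, and let $\gamma$ be the ray through $(\sigma,x(\sigma))$ with $v=\xi_1$. Near $\sigma$ we have $\Psi\le\Phi(\cdot,\gamma(\cdot))$, with equality at $\sigma$. Hence
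\[
\tfrac14\Psi''\le-\W_2[\pp]+\W_3[\pp+\qq]-\W_4[\qq].
\]
The eigenvalues in Step 1 are strictly decreasing in $l_i$, and $l_3\ge l_4+\eta$. In $\BB$ this gives $\W_3-\W_4\le-c$. In $\HH$, $\W_i$ is a smooth function of $(l_i,\xi_i)$, so $\W_3-\W_4\le-c+C|\pp|$; there $|\qq|\le C$. In both cases, using $\W_2\ge N/2$ and taking $N$ large,
\begin{equation}\label{concave}
\tfrac14\Psi''\le-\tfrac N2|\pp|^2+C|\pp|^2+C|\pp||\qq|-c|\qq|^2\le-\tfrac c2\big(|\pp|^2+|\qq|^2\big).
\end{equation}

Let $a_*$ be the position at time $\sigma_4$ of the ray through $(\sigma_3,a_3)$ and $(\sigma_1,a_1)$, and put $D=\dist(a_4,a_*)$. We have $\gamma(\sigma_1)=a_1$, and $\dist(\gamma(\sigma_i),a_i)\le C|\xi_1-\xi_i|$ for $i=3,4$. The distance between two rays is a convex function of time, and $\sigma_3<\sigma_4<\sigma_1$. It follows that $D\le C(|\pp|+|\qq|)$. By \eqref{concave}, $\Psi''\le-cD^2$ on all of $I$.

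\emph{Step 3: Stationary phase.} In $\HH$, the phases $\Phi$ form a bounded family of smooth functions with $\nabla^2\Phi\ge1$. By Lemma \ref{lem amp} and \cite[Theorem 7.7.5]{Ho}, the $x$ integral equals
\[
\tau^{-3d/2}\big(b(\sigma)e^{i\Psi(\sigma)/\tau}+O(\tau)\big),\qquad\|b\|_{C^1(I)}\le C' .
\]
In $\BB$ the phase is quadratic in $x$, and the same formula holds with no error term. Van der Corput's lemma bounds the integral of the main term by $C'\tau^{-3d/2}(1+\tau^{-1/2}D)^{-1}$. The error term is also of this size, because $D\le2R$ in $\HH$.
\end{proof}

\subsection{Concentration of sources}
Define $\mathfrak m_\tau(g)=\tau^{-d/4}\sup_{x}\|g\|_{L^1(B(x,\sqrt\tau))}$.

\begin{proposition}\label{prop source}
Let $0<\tau_n\le\tau_0$, and let $g_n:[0,1]\to L^2(X)$ be measurable, with
\[
\|g_n(\sigma)\|_{L^\infty}\le C_1\tau_n^{-d/4},\qquad\|g_n(\sigma)\|_{L^1}\le C_1\tau_n^{d/4},\qquad
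\Big\|\int_0^1U(-\tau_n\sigma)g_n(\sigma)\,d\sigma\Big\|_{L^2}\gtrsim1 .
\]
In $\HH$, assume also that $g_n(\sigma)$ is supported in $B(x_0,R)$ and that $\|\nabla g_n(\sigma)\|_{L^2}\le C_1/\tau_n$. Then $\int_0^1\mathfrak m_{\tau_n}(g_n(\sigma))\,d\sigma$ does not tend to zero.
\end{proposition}

\begin{proof}
Suppose that it tends to zero. Note that $\|g_n(\sigma)\|_{L^2}\le C_1$. In $\HH$ we must have $\tau_n\to0$. Otherwise, along a subsequence, boundedly many balls of radius $\sqrt{\tau_n}$ cover $B(x_0,R)$, and then $g_n\to0$ in $L^1_\sigma L^2_x$. We drop the index $n$ when convenient.

\emph{Step 1: Choice of times.} The curves $\mathbf h_n(\sigma)=\int_0^\sigma U(-\tau\sigma_1)g(\sigma_1)\,d\sigma_1$ are uniformly Lipschitz. Along a subsequence, all the inner products $\langle\mathbf h_n(\sigma),\mathbf h_n(\tilde\sigma)\rangle$ converge. The limit is a positive semidefinite kernel. So it equals $\langle\mathbf h(\sigma),\mathbf h(\tilde\sigma)\rangle$ for a Lipschitz curve $\mathbf h$ in a separable Hilbert space, with $\mathbf h(1)\ne\mathbf h(0)$. Such a curve is differentiable almost everywhere, and the essential range of $\mathbf h'$ contains a vector $e\ne0$.

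Fix $\eps>0$ small in terms of $\|e\|$ and $C_1$. Choose points $0<\sigma'<\sigma''<1$ at which $\mathbf h'$ exists and $\|\mathbf h'-e\|<\eps$. We shall now choose, in this order, a large $V$, a large integer $m$, a small $\eta$ and a large $N$, and then let $n\to\infty$. For $1\le j\le m$ put
\[
\delta_j=(3N)^{j-m-1},\qquad I_j=\sigma''-\delta_j[1,2],\qquad I_j'=\sigma'+\eta[2j,2j+1],\qquad I=[\sigma'',\sigma''+\delta_1].
\]
If $j<k$, every $(\sigma_1,\sigma_2,\sigma_3,\sigma_4)\in I_j\times I_k\times I_j'\times I_k'$ satisfies \eqref{nest} with $\delta=\delta_1$. For each of these intervals $J$, define the linear wave
\[
w_J(\sigma)=\avg_{\sigma_1\in J}U(\tau(\sigma-\sigma_1))g(\sigma_1),
\]
and put $w=w_I$. When $\eta$ and $1/N$ are small, the mean of $\mathbf h'$ over each $J$ is within $2\eps$ of $e$. So for large $n$,
\begin{equation}\label{close}
\|w_J-w\|_{L^2_x}\le5\eps,\qquad\|w\|_{L^2_x}\ge\|e\|/2 .
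\end{equation}

\emph{Step 2: A speed cutoff.} In $\BB$, put $\tilde w_j=w_{I_j}$ and $\psi_j=1$. In $\HH$, let $r_j=V\delta_j\le1$. Fix $\chi_0\in C_c^\infty(-1,1)$, nonnegative and equal to $1$ near $0$. For $b\in\h^d$ put $\chi_b(x)=c_j\chi_0(\dist(x,b)/r_j)$, normalized so that $\int\chi_b(x)^2\,db=1$. Define $\tilde w_j$ like $w_{I_j}$, with $U(t)$ replaced by
\[
U_j(t)=\int_{\h^d}\chi_bU(t)\chi_b\,db .
\]
The kernel of $U_j(t)$ is $K_t\psi_j$, where $\psi_j(x,a)$ is smooth and vanishes for $\dist(x,a)\ge2r_j$. Since $[U(t),\chi_b]=i\int_0^tU(t-t')[\Delta,\chi_b]U(t')\,dt'$, we have
\[
\|U_j(t)g-U(t)g\|_{L^2}\le\Big(\int\|[U(t),\chi_b]g\|_{L^2}^2\,db\Big)^{1/2}
\lesssim|t|\big(r_j^{-1}\|\nabla g\|_{L^2}+r_j^{-2}\|g\|_{L^2}\big).
\]
For $|t|\le3\tau\delta_j$ this is $O(C_1/V)+o(1)$ as $n\to\infty$. We fix $V$, depending only on $C_1$ and $\eps$, so that $\|\tilde w_j-w\|_{L^2_x}\le6\eps$ on $I$ for large $n$.

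\emph{Step 3: Many products correlate with one function.} On $I\times X$, let
\[
v_j=\tilde w_j\,w_{I_j'},\qquad\Theta=\tau^{d/4}|g|(\sgn w)^2 .
\]
Then $|\Theta|\le C_1$ and $\|\Theta\|_{L^2_x}\le C_1\tau^{d/4}$. By the definition of $w$, $\avg_I\langle w,g\rangle=\|w\|_{L^2_x}^2$. The Cauchy--Schwarz inequality therefore gives
\[
\avg_I\int w^2\overline\Theta=\tau^{d/4}\avg_I\int|w|^2|g|\ge C_1^{-1}\|w\|_{L^2_x}^4 .
\]
By \eqref{close} and Step 2, $\|v_j-w^2\|_{L^1_x}\lesssim C_1\eps$. With our choice of $\eps$ we obtain, for all $j$,
\[
\operatorname{Re}\avg_I\int v_j\overline\Theta\ge c_2:=\frac{\|e\|^4}{32C_1}.
\]
In $\BB$ let $\chi=1$. In $\HH$ fix $\chi\in C_c^\infty(B(x_0,R+1))$ with $0\le\chi\le1$ and $\chi=1$ on $B(x_0,R)$. Summing over $j$ and applying Cauchy--Schwarz again,
\begin{equation}\label{bessel}
m^2c_2^2\le C_1^2\,\tau^{d/2}\sum_{j,k}\avg_I\int\chi\,v_j\overline{v_k}.
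\end{equation}
By \eqref{ker}, $\|w_{I'_j}\|_{L^\infty(I\times X)}\lesssim(\sigma''-\sigma')^{-d/2}\tau^{-d/4}$. So $\tau^{d/2}\|v_j\|_{L^2_x}^2$ is bounded independently of $m$, $\eta$ and $N$. We fix $m$ so large that the terms with $j=k$ contribute at most half of the left side of \eqref{bessel}.

\emph{Step 4: The other terms vanish.} Let $j<k$, and express each of the four factors in $v_j\overline{v_k}$ through its kernel. In $\HH$, the amplitude $\chi\,\psi_j(\cdot,a_1)\psi_k(\cdot,a_2)$ vanishes unless $\dist(a_1,a_2)\le4V\delta_k\le4Vl_2$. In $\BB$, the regularized $x$ integrals are Gaussian and uniformly bounded, which justifies exchanging the order of integration. So Lemma \ref{lem four} applies once $N$ is large. Splitting the $a_4$ integral at distance $K\sqrt\tau$ from $a_*$, we get for any $K\ge1$
\[
\tau^{d/2}\Big|\avg_I\int\chi\,v_j\overline{v_k}\Big|\le\frac{C'}{K}+C'(K)\avg_{\sigma_4\in I_k'}\mathfrak m_\tau(g(\sigma_4)),
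\]
with constants independent of $n$. Letting $n\to\infty$ and then $K\to\infty$ contradicts \eqref{bessel}.
\end{proof}

\subsection{An improved Strichartz inequality}

\begin{proposition}\label{prop improved}
Suppose $\|f_n\|_{L^2}\lesssim1$ and $\|\T f_n\|_{L^p}\gtrsim1$. Along a subsequence, there are $\tau_n\lesssim1$ and sets $\Sigma_n\subset\R$ of diameter at most $\tau_n$ and measure $\gtrsim\tau_n$, with the following property. For each $t\in\Sigma_n$ there is a point $x_t$ such that
\[
\|U(t)f_n\|_{L^2(B(x_t,\sqrt{\tau_n}))}\gtrsim1 .
\]
In $\HH$, for each $n$, the points $x_t$ lie in a set of diameter $O(1)$.
\end{proposition}

\begin{proof}
Write $f=f_n$ and $u=\T f$.

\emph{Step 1: One scale.} This step is a variant of the atomic decomposition in \cite{KT}. Let $|G_i|\le\one_{E_i}$, where $E_i\subset\R\times X$, $|E_i|=\tau_i^{(d+2)/2}$ and $\tau_1\le\tau_2\le1$. Divide $\R$ into intervals $J$ of length $\varsigma\le1$, and let $E_i^J$ be the part of $E_i$ over $J$. Then
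\[
\|\T^*(\one_JG_1)\|_{L^2}\lesssim|E_1^J|^{1/p'},\qquad\|\T^*(\one_JG_2)\|_{L^2}\le(\varsigma|E_2^J|)^{1/2},
\]
by \eqref{str} and Minkowski's inequality respectively. Use these bounds for equal or adjacent intervals, and \eqref{ker} for the other pairs. Since $p'<2$, we obtain
\[
|\langle\T^*G_1,\T^*G_2\rangle|\lesssim|E_1|^{1/p'}(\varsigma|E_2|)^{1/2}+\varsigma^{-d/2}|E_1||E_2| .
\]
The choice $\varsigma=\tau_1^{1/4}\tau_2^{3/4}$ gives
\begin{equation}\label{orth}
|\langle\T^*G_1,\T^*G_2\rangle|\lesssim(\tau_1/\tau_2)^{1/8}\,(|E_1||E_2|)^{1/p'} .
\end{equation}

Let $u^*$ be the decreasing rearrangement of $|u|$ on $\R\times X$, and put $b_j=2^{j/p}u^*(2^j)$ for $j\in\mathbb Z$. Then $\sum b_j^p\sim\|u\|_{L^p}^p\gtrsim1$. Choose $E_j$ of measure $2^j$ on which $|u|\ge u^*(2^j)$. Then
$b_j\le\langle f,2^{-j/p'}\T^*(\one_{E_j}\sgn u)\rangle$,
so \eqref{orth} and Schur's test give $\sum_{j\le0}b_j^2\lesssim1$. For $j>0$, \eqref{str} with some $q<p$ gives $b_j\lesssim2^{-cj}$. Since $p>2$, we conclude that $b_j\gtrsim1$ for some $j\le C$. In other words, there are $\tau\lesssim1$ and $E\subset\R\times X$ with
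\begin{equation}\label{E}
|E|\sim\tau^{(d+2)/2},\qquad|u|\gtrsim\tau^{-d/4}\ \text{ on }E .
\end{equation}

\emph{Step 2: One box.} Let $G=\tau^{-1-d/4}\one_E\sgn u$. Then $\|G\|_{L^1}\sim\tau^{d/4}$, $\|G\|_{L^2}^2\sim\tau^{-1}$ and $\langle f,\T^*G\rangle\gtrsim1$. Hence
\[
1\lesssim\|\T^*G\|_{L^2}^2=\iint\langle U(t-t')G(t'),G(t)\rangle\,dt\,dt' .
\]
The region $|t-t'|\le\tau/K$ contributes $O(1/K)$ by unitarity. The region $|t-t'|\ge K\tau$ contributes $O(1/K)$ by \eqref{ker}. In $\HH$, the part of the remaining region where the two points are at distance at least $R$ contributes $O(K^{d/2}e^{-\rho R/2})$. Fix $K$ and then $R$ large. By \eqref{ker}, what is left is
\[
\lesssim K^{d/2}\tau^{-d/4}\sup_{J,B}\|G\|_{L^1(J\times B)} .
\]
Here $J$ ranges over intervals of length $2K\tau$, and $B$ over balls of radius $R$ (in $\BB$ we take $B=X$). So one such box contains a fixed proportion of $E$. We replace $E$ by this part and $\tau$ by $2K\tau$. After a time translation and an isometry, \eqref{E} holds with $E\subset[0,\tau]\times B$, where $B=B(x_0,R)$ in $\HH$.

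\emph{Step 3: The sources.} Let $E_t$ be the time slices of $E$. By \eqref{E} and conservation of mass, $|E_t|\lesssim\tau^{d/2}$. Put $g^0(\sigma)=\tau^{-d/4}\one_{E_{\tau\sigma}}\sgn u(\tau\sigma)$, so that
\begin{equation}\label{pair}
\int_0^1\langle u(\tau\sigma),g^0(\sigma)\rangle\,d\sigma\gtrsim1 .
\end{equation}
In $\BB$ take $g=g^0$. In $\HH$ take $g=\chi Pg^0$, where $P=e^{\nu^2\tau^2L}$, $\nu$ is a small constant, and $\chi$ is a fixed smooth cutoff equal to $1$ on $B(x_0,R+1)$. We have
\[
\langle u,g-g^0\rangle=\big\langle(P-1)u-P((1-\chi)u),\,g^0\big\rangle .
\]
By \eqref{smooth}, $\int_0^1\|(P-1)u(\tau\sigma)\|^2_{L^2(B)}\,d\sigma\lesssim\nu$. By Schur's test, $\|\one_BP(1-\chi)\|_{L^2\to L^2}\to0$ as $\nu\to0$, uniformly in $\tau$. We fix $\nu$ so that the real part of \eqref{pair} persists for $g$.

The operator $P$ is convolution with a positive radial kernel of bounded integral, and $\|\nabla P\|_{L^2\to L^2}\lesssim1/\tau$. Thus $g$ satisfies the hypotheses of Proposition \ref{prop source}. Since radial convolutions commute, we also have $\mathfrak m_\tau(g)\lesssim\mathfrak m_\tau(g^0)$. So along a subsequence,
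\[
\int_0^1\tau^{-d/2}\sup_x|E_{\tau\sigma}\cap B(x,\sqrt\tau)|\,d\sigma\gtrsim1 .
\]
The integrand is bounded, so it is $\gtrsim1$ on a set of measure $\gtrsim1$. Now use \eqref{E}.
\end{proof}

\section{Frames and Limiting Equations}\label{sec frames}

In this section $p=p_*$.

\subsection{Frames}
For $\kappa=(\alpha,\omega)\in[0,\infty)^2$, put $\theta=\alpha s+\omega t$ and $\beta=\rho(1-2/p)$. Consider on $\R\times\R^d$ the equation
\begin{equation}\label{family}
i\partial_tv+\partial_s^2v+e^{2\theta}\Delta_yv=\mu e^{\beta\theta}F(e^{\beta\theta}v).
\end{equation}

\begin{definition}
A \emph{frame} consists of a time $t_0$, an element $\pi\in\G$, a scale $\lambda>0$, and in $\HH$ a frequency $\xi\ge0$. Given $u$ on $\R\times X$, let $\tilde u(t)=\pi[t]^{-1}u(t_0+t)$. Define $v$ and $\kappa$ by
\begin{align*}
\tilde u(t,s,y)&=\lambda^{-d/2}e^{\rho s+i\xi s-i\xi^2t}\,v\Big(\frac t{\lambda^2},\frac{s-2\xi t}\lambda,\frac y\lambda\Big),&\kappa&=(\lambda,2\xi\lambda^2)&&\text{in }\HH,\\
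\tilde u(t,s,y)&=\lambda^{-d/2}e^{2\rho t-i|y|^2/2}\,v\Big(\frac t{\lambda^2},\frac s\lambda,\frac{e^{2t}y}\lambda\Big),&\kappa&=(0,2\lambda^2)&&\text{in }\BB .
\end{align*}
The \emph{transform} of $u$ is $w=e^{\beta\theta}v$.
\end{definition}

Direct substitution, using \eqref{horo} in $\HH$, shows that $u$ solves \eqref{eq} if and only if $v$ solves \eqref{family}. The same is true of the linear equations. Moreover,
\[
\|v(t)\|_{L^2(\R^d)}=\|u(t_0+\lambda^2t)\|_{L^2(X)},\qquad\|w\|_{L^p(J\times\R^d)}=\|u\|_{Z(t_0+\lambda^2J)} .
\]
Thus \eqref{family} is a copy of model $\HH$ if $\alpha>0$, and of model $\BB$ if $\alpha=0<\omega$. It is the Euclidean equation if $\kappa=0$.

Let $U_\kappa(t,t')$ be the unitary propagator of the linear part of \eqref{family}, and put
\begin{gather*}
E_\kappa(t,t')=e^{\beta\theta(t)}U_\kappa(t,t')e^{\beta\theta(t')},\\
\T_\kappa\phi=e^{\beta\theta}U_\kappa(t,0)\phi,\qquad\D_\kappa G=\int_{-\infty}^tE_\kappa(t,t')G(t')\,dt' .
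\end{gather*}
By \eqref{disp}, \eqref{str} and their Euclidean analogues, we have uniformly in $\kappa$
\begin{equation}\label{unif}
\|\T_\kappa\|_{L^2\to L^p}+\|\D_\kappa\|_{L^{p'}\to L^p}\lesssim1,\qquad\|E_\kappa(t,t')\|_{L^{p'}\to L^p}\lesssim|t-t'|^{-2/p}.
\end{equation}
Equation \eqref{volt} with $\zeta=\T f$ becomes an equation in the fixed space $L^p(\R^{1+d})$:
\begin{equation}\tag*{$(\kappa,J,\phi)$}
w=\one_J\big(\T_\kappa\phi-i\mu\D_\kappa F(w)\big).
\end{equation}
Here $\T_\kappa\phi$ is the transform of $\T f$, so that $\|\phi\|_{L^2}=\|f\|_{L^2}$. We refer to this equation by the triple $(\kappa,J,\phi)$.

\subsection{Continuity in the parameter}
Let $\kappa_n\to\kappa$, and write $U_n,E_n,\T_n,\D_n,\theta_n$ for the objects belonging to $\kappa_n$.

\begin{lemma}\label{lem conv}
\begin{enumerate}
\item $\T_n\to\T_\kappa$ and $\D_n\to\D_\kappa$ strongly, as operators into $L^p(\R^{1+d})$.
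\item If $\phi_n\rightharpoonup\phi$ in $L^2$ and $G_n\rightharpoonup G$ in $L^{p'}$, then $\T_n\phi_n\to\T_\kappa\phi$ and $\D_nG_n\to\D_\kappa G$ in $L^2_{\rm loc}(\R^{1+d})$.
\end{enumerate}
\end{lemma}

\begin{proof}
First, $U_n(t,t')\to U_\kappa(t,t')$ strongly on $L^2$. Indeed, the functions $U_n(\cdot,t')\phi$ are bounded in $L^2$ and weakly equicontinuous. Any weak limit solves the limiting linear equation in distributions, with data $\phi$. Such a solution is unique, by the Fourier transform if $\alpha=0$ and by essential self-adjointness of $\Delta_{\h^d}$ if $\alpha>0$. Since the norms are preserved, the convergence is strong.

Next we claim that, for fixed $t\ne t'$,
\begin{equation}\label{C1}
\begin{gathered}
\text{the kernels of $U_n(t,t')$ are bounded in $C^1_{\rm loc}(\R^{2d})$, and}\\
\sup_n\|e^{\rho\theta_n}U_n(t,t')e^{\rho\theta_n(t')}\|_{L^1\to L^\infty}<\infty .
\end{gathered}
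\end{equation}
We may take $t>t'$. If $\alpha_n=0$, the kernel is an explicit Gaussian and \eqref{C1} is clear. If $\alpha_n>0$, drop the index and write $\theta'=\alpha s'+\omega t'$. Let $r$ be the hyperbolic distance between $(\theta,\alpha y)$ and $(\theta',\alpha y')$. Since $r^2$ is a smooth function of $\cosh r$, \eqref{horo} gives $r^2=(\theta-\theta')^2+b\,\alpha^2|y-y'|^2$, where $b$ is a smooth function of $(\theta,\theta',\alpha^2|y-y'|^2)$. The large terms in $r^2/(4\alpha^2(t-t'))$ cancel against the phase of the frame, and the kernel equals
\[
(t-t')^{-d/2}e^{-\rho(\theta+\theta')}A\big(\alpha^2(t-t'),r^2\big)\exp\Big(i\,\frac{(s-s')^2+b|y-y'|^2}{4(t-t')}\Big).
\]
So \eqref{C1} follows from Lemma \ref{lem amp} and \eqref{ker}.

(1) Let $G\in C_c^\infty(\R^{1+d})$ and $t\ne t'$. The functions $v_n=U_n(t,t')e^{\beta\theta_n(t')}G(t')$ converge in $L^2$. By \eqref{C1},
$|e^{\beta\theta_n}v_n|^p=|e^{\rho\theta_n}v_n|^{p-2}|v_n|^2\lesssim|v_n|^2$.
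Hence $E_n(t,t')G(t')\to E_\kappa(t,t')G(t')$ in $L^p(\R^d)$. The function $|t|^{-2/p}$ is locally integrable, and its $p$-th power is integrable at infinity. So \eqref{unif} and dominated convergence give
\[
\D_nG\to\D_\kappa G,\qquad\T_n\T_n^*G\to\T_\kappa\T_\kappa^*G\qquad\text{in }L^p .
\]
Also $\T_n^*G\to\T_\kappa^*G$ in $L^2$, and so $\T_n\phi\to\T_\kappa\phi$ for $\phi=\T_\kappa^*G$. These $\phi$ are dense, because $\T_\kappa$ is injective. Now use \eqref{unif}.

(2) By (1) we may assume $\phi=0$ and $G=0$. Let $v_n=U_n(t,0)\phi_n$, so that $v_n(t)\rightharpoonup0$ for each $t$. For a bounded interval $J$ and a ball $B$, duality gives
\[
\|v_n\|_{L^2(J\times B)}^4\le\|\phi_n\|_{L^2}^2\int_J\int_J\big\langle U_n(t,t')\one_Bv_n(t'),\one_Bv_n(t)\big\rangle\,dt\,dt' .
\]
The integrand is bounded. For $t\ne t'$ it tends to zero, by \eqref{C1} and the Arzel\`a--Ascoli theorem. This proves the claim for $\T_n$.

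For $\D_n$, divide $J$ into intervals $[t_i,t_{i+1}]$ of length $\eps$. On such an interval,
\[
e^{-\beta\theta_n}\D_nG_n(t)=U_n(t,0)\T_n^*(\one_{(-\infty,t_i)}G_n)+U_n(t,0)\T_n^*(\one_{(t_i,t)}G_n).
\]
By (1), $\T_n^*(\one_{(-\infty,t_i)}G_n)\rightharpoonup0$, so the first term tends to zero in $L^2_{\rm loc}$. The squared $L^2(J\times\R^d)$ norm of the second term is at most
$C\eps\sum_i\|G_n\|^2_{L^{p'}([t_i,t_{i+1}]\times\R^d)}\lesssim\eps$,
because $p'<2$. Let $\eps\to0$.
\end{proof}

\begin{corollary}\label{cor approx}
Let $J_n\to J$ be intervals whose endpoints converge in $[-\infty,\infty]$.
\begin{enumerate}
\item Suppose $\phi_n\rightharpoonup\phi$, and $(\kappa_n,J_n,\phi_n)$ have solutions $w_n$ bounded in $L^p$. Then $(\kappa,J,\phi)$ has a solution $w\in L^p$, and $w_n\to w$ locally in measure.
\item Suppose $(\kappa,J,\phi)$ has a solution $w\in L^p$. Suppose also that $r_n\rightharpoonup0$, and $(\kappa_n,J_n,r_n)$ have solutions $w_n'$ bounded in $L^p$. Then for large $n$, $(\kappa_n,J_n,\phi+r_n)$ has a solution $w_n$, and $\|w_n-w-w_n'\|_{L^p}\to0$.
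\end{enumerate}
\end{corollary}

\begin{proof}
(1) Along a subsequence, $F(w_n)\rightharpoonup G$ in $L^{p'}$. By Lemma \ref{lem conv}(2), $w_n$ converges locally in measure to $w=\one_J(\T_\kappa\phi-i\mu\D_\kappa G)$. Hence $G=F(w)$. By Lemma \ref{lem stab}, the limit does not depend on the subsequence.

(2) By (1) and uniqueness, $w_n'\to0$ locally in measure. Let $\tilde w_n=\one_{J_n}w+w_n'$. The error made by $\tilde w_n$ in $(\kappa_n,J_n,\phi+r_n)$ is
\[
\one_{J_n}\big(w-\T_n\phi+i\mu\D_nF(\one_{J_n}w)\big)+i\mu\one_{J_n}\D_n\big(F(\tilde w_n)-F(\one_{J_n}w)-F(w_n')\big).
\]
The first term tends to zero in $L^p$ by Lemma \ref{lem conv}(1). In the second, the argument of $\D_n$ is $O(|w|^{p-2}|w_n'|+|w||w_n'|^{p-2})$. This tends to zero in $L^{p'}$, since $w$ is fixed while $w_n'$ is bounded in $L^p$ and tends to zero locally in measure. Apply Lemma \ref{lem stab}.
\end{proof}

\begin{remark}\label{rem sharp}
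Let $\mu=-1$, $\kappa_n=(\lambda_n,0)$ with $\lambda_n\to0$, and $J_n=J=(0,T)$. Apply Corollary \ref{cor approx}(2) with $\phi=Q$, $w=\one_Je^{it}Q$ and $r_n=0$. We obtain solutions on $\h^d$ of mass $M(Q)$ with $\|u_n\|^p_{Z([0,\lambda_n^2T])}\to T\|Q\|_{L^p}^p$. As $T$ is arbitrary, the bound in Theorem \ref{thm foc}(1) fails for $M=M(Q)$.
\end{remark}

\subsection{The inverse Strichartz inequality}

\begin{proposition}\label{prop inverse}
Suppose $\|f_n\|_{L^2}\lesssim1$ and $\|\T f_n\|_{L^p}\gtrsim1$. Along a subsequence there are frames with $\kappa_n\to\kappa\in[0,\infty)^2$, in which the transforms $\T_n\phi_n$ of $\T f_n$ satisfy $\phi_n\rightharpoonup\phi\ne0$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop improved}, and drop the index $n$. For $t\in\Sigma$, let $\chi_t=\chi_1(\dist(\cdot,x_t)/\sqrt\tau)$, where $\chi_1$ is a fixed smooth cutoff with values in $[0,1]$ that equals $1$ on $[0,1]$. The vectors $h_t=U(-t)\chi_tU(t)f$ are bounded, and $\langle h_t,f\rangle\gtrsim1$. Choose $m$ points of $\Sigma$ at mutual distances $\gtrsim\tau/m$. The sum of the corresponding $h_t$ has norm $\gtrsim m$. For a large fixed $m$, two of these points $t_0<t_1$ therefore satisfy $|\langle h_{t_0},h_{t_1}\rangle|\gtrsim1$.

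It follows that $\|\chi_{t_1}U(t_1-t_0)\chi_{t_0}U(t_0)f\|_{L^2}\gtrsim1$. So for some $a$ in the support of $\chi_{t_1}$,
\begin{equation}\label{packet}
\Big|\int_XK_{t_1-t_0}(x,a)\,\chi_{t_0}(x)\,U(t_0)f(x)\,dx\Big|\gtrsim\tau^{-d/4},\qquad t_1-t_0\sim\tau .
\end{equation}
Let $\zeta=-\nabla_x\varphi_{t_1-t_0}(x_{t_0},a)$. We take the frame with time $t_0$ and scale $\lambda=\sqrt\tau$. In $\BB$, let $\pi=W(x_{t_0},\zeta)$. In $\HH$, let $\xi=|\zeta|$, and let $\pi$ move the point $(s,y)=0$ to $x_{t_0}$ and the vector $\xi\nabla s$ to $\zeta$. There $\dist(x_{t_0},a)\lesssim1$, so $\xi\lesssim1/\tau$. In both models $\kappa_n$ is bounded, and we may assume that it converges.

The sum of the phase of the kernel and the phase of the frame has zero gradient at $x_{t_0}$, and Hessian $O(1/\tau)$ on the support of $\chi_{t_0}$. So in the variables of the frame, \eqref{packet} reads $|\langle\phi_n,\Xi_n\rangle|\gtrsim1$. By Lemma \ref{lem amp}, the functions $\Xi_n$ are bounded in $C^1$, and they are supported in a fixed ball. They are therefore precompact in $L^2$, and every weak limit of $\phi_n$ is nonzero.
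\end{proof}

\section{Proof of Proposition \ref{prop key}}\label{sec key}

\subsection{The critical power}
Let $f_n=u_n(0)$. By \eqref{bad} and Proposition \ref{prop LWP}(2), $\|\T f_n\|_{L^p}\gtrsim1$. Take the frames of Proposition \ref{prop inverse}, with times $t_n$, elements $\pi_n$ and scales $\lambda_n$. Let $J_n$ be the interval $I_n\cap\{t>0\}$ in the time variable of the frame. Its left endpoint is $T_n=-t_n/\lambda_n^2$. The transform of $u_n$ solves $(\kappa_n,J_n,\phi_n)$, and its $L^p$ norm tends to infinity.

Put $r_n=\phi_n-\phi\rightharpoonup0$. We may assume that $J_n\to J$, that $T_n\to T\in[-\infty,\infty]$, and that $\|r_n\|_{L^2}^2\to M'$. Weak convergence gives
\[
\|\phi\|_{L^2}^2+M'\le M_c,\qquad\phi\ne0 .
\]

\textbf{Case 1: $M'>0$.} Then $\|\phi\|_{L^2}^2<M_c$ and $M'<M_c$. The equations $(\kappa_n,J_n,\phi)$ and $(\kappa_n,J_n,r_n)$ are transforms of Cauchy problems on $X$, posed on intervals of length at most $\ell$. By the definition of $M_c$, they have solutions bounded in $L^p$ for large $n$. Corollary \ref{cor approx}(1) shows that $(\kappa,J,\phi)$ has a solution in $L^p$. Then Corollary \ref{cor approx}(2) and uniqueness bound the transform of $u_n$ in $L^p$. This is a contradiction.

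\textbf{Case 2: $M'=0$ and $T=\pm\infty$.} By Lemma \ref{lem conv}(1), $\T_n\phi_n$ converges in $L^p$. If $T=\infty$, its norm on $\{t>T_n\}$ tends to zero. So $\|\T f_n\|_{Z((0,\infty))}\to0$, and Proposition \ref{prop LWP}(2) contradicts \eqref{bad}. If $T=-\infty$, the same argument applies for negative times.

\textbf{Case 3: $M'=0$, $T$ is finite, and $\lambda_n\to0$.} If $X=\BB$, then $\kappa=0$. If $X=\HH$, then $\kappa=(0,\omega)$. So $(\kappa,J,\phi)$ is a Cauchy problem for the Euclidean equation or, only when $X=\HH$, for the beam equation. Its mass is at most $M_c<M_*$. By Theorem \ref{thm D} or Theorem \ref{thm beam}, it has a solution in $L^p$. The equations $(\kappa_n,J_n,r_n)$ have small solutions, since $r_n\to0$. Corollary \ref{cor approx}(2) again gives a contradiction.

\textbf{Case 4: $M'=0$, $T$ is finite, and $\lambda_n\to\lambda>0$.} Then $t_n$ converges, and in $\HH$ so does the frequency $\xi_n$. By the definition of a frame, $U(t_n)f_n=\pi_n\psi_n$, where $\psi_n$ converges in $L^2(X)$. Thus $f_n=\pi_n[-t_n]\,U(-t_n)\psi_n$, with $\pi_n[-t_n]\in\G$ and $U(-t_n)\psi_n$ convergent. This is the desired conclusion. \qed

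\subsection{Subcritical powers}\label{ssec sub}
Let $X=\HH$ and $2<p<p_*$. We now use only frames with $\lambda=1$ and $\xi=0$. For these, the transformation to \eqref{family} is valid for every $p$, and $\kappa_n=(1,0)$ is constant. Lemma \ref{lem conv}(1) is then trivial. The proofs of Lemma \ref{lem conv}(2) and Corollary \ref{cor approx} use only \eqref{str} and \eqref{C1}, so they are unchanged.

It remains to prove Proposition \ref{prop inverse} with such frames. Let $u=\T f_n$ and fix $q\in(2,p)$. By \eqref{str}, $u$ is bounded in $L^q$ and in $L^{p_*}$. So for a small constant $c$, the set $\{c\le|u|\le1/c\}$ carries at least half of $\|u\|_{L^p}^p$. This gives \eqref{E} with $\tau=1$. Step 2 of the proof of Proposition \ref{prop improved} uses nothing else. It gives a box $J\times B$ of bounded size with $\|u\|_{L^2(J\times B)}\gtrsim1$. Center the frame at this box. By Lemma \ref{lem conv}(2), every weak limit of $\phi_n$ is nonzero.

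The proof of Proposition \ref{prop key} now proceeds as above, and Case 3 does not occur. \qed

\section{Proof of Proposition \ref{prop rigid}}\label{sec rigid}

Let $u(t)=\pi_t\psi_t$ be almost periodic. For $j\in\R$, put $u^{(j)}(t)=\pi_j[t]^{-1}u(j+t)$. This is the solution with data $\psi_j$. By Proposition \ref{prop LWP}, $\sup_j\|u\|_{Z([j,j+1])}<\infty$, and
\begin{equation}\label{compact}
\{u^{(j)}:j\in\R\}\ \text{is precompact in }C([-1,2];L^2)\cap Z([-1,2]).
\end{equation}

Up to an arbitrarily small error in $L^2$, the functions $u(t)$ are uniformly bounded in $L^{p'}$. So \eqref{disp} shows that $U(-T)u(T)\rightharpoonup0$ as $T\to\pm\infty$. As in \cite{TVZ08}, Duhamel's formula then gives
\begin{equation}\label{nowaste}
u(t)=i\mu\wlim_{T\to\infty}\int_t^TU(t-t')F(u(t'))\,dt'=-i\mu\wlim_{T\to\infty}\int_{-T}^tU(t-t')F(u(t'))\,dt' .
\end{equation}

\subsection{Differences of almost periodic solutions}
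Let $\tilde u$ be a time translate of $u$, or its image under a symmetry. Then $\tilde u$ also satisfies \eqref{nowaste}. For $j\in\mathbb Z$ put
\begin{gather*}
\delta=\tilde u-u,\qquad\tilde u^{(j)}(t)=\pi_j[t]^{-1}\tilde u(j+t),\qquad\delta^{(j)}=\tilde u^{(j)}-u^{(j)},\\
g_j=\|F(\tilde u)-F(u)\|_{L^{p'}([j,j+1]\times X)} .
\end{gather*}
The numbers $g_j$ are bounded. The first formula in \eqref{nowaste} and \eqref{str} give
\begin{equation}\label{single}
\|\delta(0)\|_{L^2}\lesssim\sum_{j\ge0}g_j .
\end{equation}
Now pair the two formulas in \eqref{nowaste}. Use \eqref{str} for nearby intervals, and Lemma \ref{lem high} or \eqref{disp} for distant ones. This gives
\begin{equation}\label{double}
\|\Pi\delta(0)\|_{L^2}^2\lesssim\sum_{j\ge0>k}\langle j-k\rangle^{-3}g_jg_k\ \ \text{in }\HH,\qquad
\|\delta(0)\|_{L^2}^2\lesssim\sum_{j\ge0>k}e^{-c(j-k)}g_jg_k\ \ \text{in }\BB .
\end{equation}
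The next lemma controls $g_j$ by finitely many weak measurements of $\delta$. Let $\vartheta=5/4$ in $\HH$ and $\vartheta=4$ in $\BB$.

\begin{lemma}\label{lem fred}
Let $\mathcal S\subset Z([0,1])$ be compact and $\eps>0$. There are $\Xi_1,\dots,\Xi_m\in C_c^\infty((0,1)\times X)$, depending only on $\mathcal S$ and $\eps$, such that whenever $u^{(j)},\tilde u^{(j)}\in\mathcal S$,
\[
g_j\le\eps\sum_{l\ge0}\langle l\rangle^{-\vartheta}g_{j+l}+\sum_{i=1}^m|\langle\delta^{(j)},\Xi_i\rangle| .
\]
\end{lemma}

\begin{proof}
Put $\|G\|_Y=\sum_{l\ge0}\langle l\rangle^{-\vartheta}\|G\|_{L^{p'}([l,l+1]\times X)}$, and $\mathcal AG(t)=\int_t^\infty U(t-t')G(t')\,dt'$ for $t\in[0,1]$. By \eqref{disp} and \eqref{str}, $\mathcal A:Y\to Z([0,1])$ is bounded. Its restriction to functions supported in $\{t\ge l\}$ has norm tending to zero as $l\to\infty$. Hence Lemma \ref{lem conv}(2), for a constant frame and with time reversed, shows that $\mathcal A$ maps bounded sets to precompact subsets of $L^2_{\rm loc}([0,1]\times X)$. (For $p<p_*$, see Section \ref{ssec sub}.)

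By \eqref{nowaste}, $\delta^{(j)}=\mathcal AG$ with $G=i\mu(F(\tilde u^{(j)})-F(u^{(j)}))$. On $[0,1]$ we have $|G|\le V|\delta^{(j)}|$, where $V=C(|u^{(j)}|+|\tilde u^{(j)}|)^{p-2}$ ranges over a compact subset of $L^{p/(p-2)}$. So it suffices to find $\Xi_i$ such that
\[
\|V\mathcal AG\|_{L^{p'}}\le\eps\|G\|_Y+\sum_i|\langle\mathcal AG,\Xi_i\rangle|
\]
for all $G\in Y$ and all $V$ in that compact set.

Suppose that this is impossible. Let $(\Xi_i)$ be a sequence of test functions that is dense in $L^{p'}$. Then there are $G_n$ with $\|G_n\|_Y=1$, and $V_n\to V$, such that
$\|V_n\mathcal AG_n\|_{L^{p'}}>\eps+n\sum_{i\le n}|\langle\mathcal AG_n,\Xi_i\rangle|$.
The left side is bounded. So $\mathcal AG_n\to0$ weakly in $L^p$, and hence strongly in $L^2_{\rm loc}$. Approximating $V$ by bounded functions of compact support, we find that the left side tends to zero. This is a contradiction.
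\end{proof}

\subsection{Regularity in hyperbolic space}
Take $\tilde u(t)=u(t+h)$ with $|h|\le1$. Then $\tilde u^{(j)}=u^{(j)}(\cdot+h)$, and by \eqref{compact} these functions stay in a fixed compact subset of $Z([0,1])$. Moving the translation onto the test function gives $|\langle\delta^{(j)},\Xi_i\rangle|\lesssim|h|$. Lemma \ref{lem fred} with a small $\eps$ yields $\sup_jg_j\le\frac12\sup_jg_j+C|h|$. So $g_j\lesssim|h|$, and \eqref{double} gives $\|\Pi u(h)-\Pi u(0)\|_{L^2}\lesssim|h|$.

The constants are the same for all time translates of $u$. Thus $\Pi u$ is Lipschitz with values in $L^2$, and $\partial_t\Pi u\in L^\infty_tL^2_x$. For almost every $t$ we have $F(u(t))\in L^{p'}\subset H^{-1}$, and therefore
\[
L\Pi u(t)=-i\partial_t\Pi u(t)+\mu\Pi F(u(t))\in H^{-1}.
\]
So $\Pi u(t)\in H^1$. Since $(1-\Pi)u(t)\in H^1$ as well, this proves Proposition \ref{prop rigid}(1). \qed

\subsection{Regularity and decay for the beam equation}
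Absorbing phases into $\psi_t$, we may write $\pi_t=W(z_t)$. For $0\le t\le1$ we have $W(z_{j+t})\psi_{j+t}=W(\Gamma_tz_j)u^{(j)}(t)$. Both $\psi_{j+t}$ and $u^{(j)}(t)$ lie in a fixed compact set not containing $0$. Since $W(z)\rightharpoonup0$ as $|z|\to\infty$, it follows that
\begin{equation}\label{slow}
|z_{j+t}-\Gamma_tz_j|\lesssim1\qquad(j\in\R,\ 0\le t\le1).
\end{equation}

\begin{lemma}\label{lem sigma}
We have $\sup_t\big(\|\nabla\psi_t\|_{L^2}+\|x\psi_t\|_{L^2}\big)<\infty$.
\end{lemma}

\begin{proof}
The constants below are the same for all the solutions $u^{(t_0)}$. So it suffices to bound $\psi_0$ when $z_0=0$.

The phase space is the sum of three $\Gamma_t$-invariant subspaces. On the plane $E_0$ of the variable $s$ and its dual, $\Gamma_t$ grows at most linearly. On the subspaces $E_\pm=\{((0,y),\pm(0,y))\}$, it acts as multiplication by $e^{\pm2t}$. Let $\zeta$ be a unit vector in $E_0$ or $E_-$, and put $\zeta_j=\Gamma_j\zeta$ and $c_j=[\zeta_j,z_j]$. Then $c_0=0$, and by \eqref{slow},
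\[
|c_{j+1}-c_j|=\big|[\zeta_{j+1},z_{j+1}-\Gamma_1z_j]\big|\lesssim|\zeta_j| .
\]
Let $c_*=0$ if $\zeta\in E_0$, and $c_*=\lim_{j\to\infty}c_j$ if $\zeta\in E_-$. Then $|c_*|\lesssim1$, and $b_j:=|\zeta_j|+|c_j-c_*|$ satisfies
\[
b_j\lesssim\langle j\rangle^2\quad(\zeta\in E_0,\ j\in\mathbb Z),\qquad b_j\lesssim e^{-2j}\quad(\zeta\in E_-,\ j\ge0).
\]

Take $\tilde u(t)=e^{-ihc_*}W(h\Gamma_t\zeta)u(t)$. By \eqref{weyl},
\[
\tilde u^{(j)}(t)=e^{ih(c_j-c_*)}W(h\Gamma_t\zeta_j)u^{(j)}(t).
\]
If $|h\zeta_j|\le1$, these functions lie in a fixed compact subset of $Z([0,1])$, and $|\langle\delta^{(j)},\Xi_i\rangle|\lesssim|h|b_j$. If $|h\zeta_j|>1$, then $g_j\lesssim1\le|h|b_j$. In either case, by Lemma \ref{lem fred},
\[
g_j\le\eps\sum_{l\ge0}\langle l\rangle^{-4}g_{j+l}+C_\eps|h|b_j .
\]
Fix $\eps$ small. If $\zeta\in E_0$, we divide by $\langle j\rangle^2$, take the supremum over $j$, and absorb the sum. This gives $g_j\lesssim|h|\langle j\rangle^2$, so $\|\delta(0)\|_{L^2}\lesssim|h|$ by \eqref{double}. If $\zeta\in E_-$, we take the supremum over $j\ge j_0$ for each $j_0\ge0$ and absorb the sum. This gives $g_j\lesssim|h|e^{-2j}$ for $j\ge0$, so $\|\delta(0)\|_{L^2}\lesssim|h|$ by \eqref{single}.

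In both cases $\|W(h\zeta)\psi_0-\psi_0\|_{L^2}\lesssim|h|$. The time reversal $u\mapsto\overline{u(-t)}$ exchanges $E_-$ and $E_+$, so the same bound holds for $\zeta\in E_+$. The generators of the groups $W(h\zeta)$ span the components of $x$ and $-i\nabla$. This proves the lemma.
\end{proof}

\subsection{The virial argument}
By Lemma \ref{lem sigma} and \eqref{slow}, $\nabla u$ and $xu$ lie in $L^\infty_{\rm loc}(\R;L^2)$. Also, the variance of $|u(t)|^2dx$ is bounded uniformly in $t$. The usual moment identities hold at this regularity (see \cite[Section 6.5]{Caz} and \cite{Car}). First, the vector
\[
\Big(\int x|u|^2,\ \operatorname{Im}\int\bar u\nabla u\Big)
\]
evolves by $\Gamma_t$. Applying a symmetry, we may assume that it vanishes identically. Then $\int|x|^2|u|^2$ is bounded on $\R$. Second,
\[
\frac{d^2}{dt^2}\int|x|^2|u|^2=8\|yu\|_{L^2}^2+8\Big(\|\nabla u\|_{L^2}^2+\frac{\mu d}{d+2}\|u\|_{L^p}^p\Big).
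\]
The bracket is nonnegative if $\mu=1$. If $\mu=-1$ and $M(u)<M(Q)$, it is nonnegative by the sharp Gagliardo--Nirenberg inequality \cite{We}
\[
\|u\|_{L^p}^p\le\frac{d+2}d\Big(\frac{M(u)}{M(Q)}\Big)^{2/d}\|\nabla u\|_{L^2}^2 .
\]
Since $u\ne0$, the function $\int|x|^2|u|^2$ is strictly convex and bounded on $\R$. This is impossible, and Proposition \ref{prop rigid}(2) follows. \qed

\end{document}
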